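\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\cx}{\mathbb{C}}
\newcommand{\rl}{\mathbb{R}}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\dbar}{\ol\partial}
\newcommand{\bs}{\mathcal{O}_{L^2}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title[Closed range on pseudoconcave domains]{Closed range of $\dbar$ on pseudoconcave domains in projective space and other complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that $\dbar$, acting on $L^2$ sections of a holomorphic vector bundle, has closed range on every pseudoconcave domain with Lipschitz boundary in $\cp^n$, $n\geq 3$. Dually, the $\dbar$-equation in degree $n-1$ is solvable in every Sobolev space $W^k$, $k\geq1$, on the pseudoconvex complement. These results come from a criterion valid in any complex manifold: the only obstruction is a compact lamination by complex hypersurfaces lying in the boundary. On projective manifolds the criterion has a converse.
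\end{abstract}
\maketitle

\section{Introduction}

\subsection{Results}
Let $X$ be a connected Hermitian manifold of dimension $n\geq2$, and let $V\Subset\wt\Omega$ be open subsets of $X$ with $\emptyset\neq V\neq X$. As in \cite{CLS}, we call $\Omega=\wt\Omega\setminus\ol V$ an {\em annulus} and $V$ its {\em hole}. We allow $\wt\Omega=X$. If $X$ is compact and $V$ is pseudoconvex (that is, locally Stein), then $X\setminus\ol V$ is called {\em pseudoconcave}.

For a Hermitian holomorphic vector bundle $E$ on $X$, we ask whether the maximal realization
\[ \dbar:L^2(\Omega,E)\dashrightarrow L^2_{0,1}(\Omega,E) \]
has closed range, or equivalently whether the $L^2$-Dolbeault group $H^{0,1}_{L^2}(\Omega,E)$ is Hausdorff. The kernel of this operator is denoted by $\bs(\Omega,E)$. We write $H^{0,q}_{W^k}(V,E)=0$ if every $\dbar$-closed $E$-valued $(0,q)$-form with coefficients in the Sobolev space $W^k(V)$ is $\dbar$ of a form with coefficients in $W^k(V)$.

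In $\cx^n$, closed range was proved for smooth pseudoconvex holes by Shaw \cite{Sh}. Chakrabarti, Laurent-Thi\'ebaut and Shaw \cite{CLS} treated holes which are products or intersections, and related the problem to $W^1$ estimates on the hole (see also \cite{LS,CH}). In an arbitrary manifold, the case of a strictly pseudoconcave boundary is classical \cite{An,Ho1}. For weakly pseudoconcave domains in $\cp^n$, the $\dbar$-equation has been solved in $W^k$ with $k\geq1$ (see \cite{HI,CSW,FS}). The $L^2$ problem, and the dual problem of $W^1$ estimates on pseudoconvex domains, were left open there even for $\mathcal C^\infty$ boundaries. Our first result settles the $L^2$ problem in degree $(0,1)$ when $n\geq3$.

\begin{thm}\label{thm-proj}
Let $V\subsetneq\cp^n$, $n\geq3$, be a non-empty pseudoconvex open set with Lipschitz boundary. Let $\Omega=\cp^n\setminus\ol V$, and let $E$ be a holomorphic vector bundle on $\cp^n$. Then:
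\begin{enumerate}
\item $H^{0,1}_{L^2}(\Omega,E)$ is Hausdorff.
\item Every holomorphic section of $E$ on $\Omega$ extends holomorphically to $\cp^n$.
\item $H^{0,n-1}_{W^k}(V,E)=0$ for every integer $k\geq1$.
\end{enumerate}
\end{thm}

Taking for $E$ the bundle of $(p,0)$-forms, we see that $H^{p,1}_{L^2}(\Omega)$ is Hausdorff and $H^{p,n-1}_{W^k}(V)=0$ for all $p$. For functions, parts (1) and (2) give the inequality
\begin{equation}\label{eq-poincare}
\inf_{c\in\cx}\norm{u-c}_{L^2(\Omega)}\leq C\norm{\dbar u}_{L^2(\Omega)},\qquad u\in\operatorname{Dom}\dbar .
\end{equation}

Kohn's method of weights \cite{Ko} requires a strictly plurisubharmonic function near the boundary, and no such function is at our disposal. We use instead a geometric criterion. By a {\em lamination} we mean a non-empty compact set $\Lambda\subset X$ which, near each of its points and in suitable holomorphic coordinates, coincides with a union of disjoint holomorphic graphs $w=f_t(z)$ over a fixed ball in $\cx^{n-1}$. These graphs are its {\em plaques}.

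\begin{thm}\label{thm-general}
Let $V\Subset\wt\Omega\subset X$, where $V$ is pseudoconvex with Lipschitz boundary, and suppose that $bV$ contains no lamination. If $H^{0,1}_{L^2}(\wt\Omega,E)$ is Hausdorff, then so is $H^{0,1}_{L^2}(\Omega,E)$, and the closure of $\bs(\wt\Omega,E)|_\Omega$ has finite codimension in $\bs(\Omega,E)$.
\end{thm}

No convexity or curvature condition is imposed on $X$ or $E$. When $X$ is projective, the hypothesis on $bV$ is also necessary.

\begin{thm}\label{thm-converse}
Let $X$ be a projective manifold, let $V\subset X$ be pseudoconvex with Lipschitz boundary, and let $\Omega=X\setminus\ol V$. The following are equivalent:
\begin{enumerate}
\item $bV$ contains no lamination.
\item For every holomorphic vector bundle $E$ on $X$, the group $H^{0,1}_{L^2}(\Omega,E)$ is Hausdorff and $\bs(\Omega,E)$ is finite dimensional.
\end{enumerate}
If $X=\cp^n$, it is enough to assume {\rm(2)} for the trivial line bundle.
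\end{thm}

In Proposition~\ref{prop-none} we show that condition (1) always holds in $\cp^n$ for $n\geq3$. This is the only place where $n\geq 3$ is used. In the projective plane we obtain a characterization.

\begin{cor}\label{cor-plane}
Let $V\subsetneq\cp^2$ be a non-empty pseudoconvex open set with Lipschitz boundary, and let $\Omega=\cp^2\setminus\ol V$. The following are equivalent:
\begin{enumerate}
\item $bV$ contains no lamination.
\item Every holomorphic function on $\Omega$ is constant.
\item The inequality \eqref{eq-poincare} holds.
\item $H^{2,1}_{W^1}(V)=0$.
\item $H^{0,1}_{W^k}(V,E)=0$ for all $k\geq1$ and all holomorphic vector bundles $E$ on $\cp^2$.
\end{enumerate}
\end{cor}

\subsection{Remarks}
The hypothesis of Theorem~\ref{thm-general} is automatic in a Stein manifold, by the maximum principle. In general both parts of condition (2) in Theorem~\ref{thm-converse} can fail. The Bergman space is infinite dimensional when $\Omega$ is the product of a disc with $\cp^1$, and Chakrabarti and Shaw \cite{ChS} have shown that closed range fails on a certain domain with Levi-flat boundary.

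The idea of the proof of Theorem~\ref{thm-general} is as follows. If the required estimate fails, a sequence of almost holomorphic sections concentrates on a compact subset of $bV$. An estimate on two-dimensional slices shows that this subset has pseudoconvex complement. By theorems of Shcherbina \cite{Shc} and Chirka \cite{Chi}, it is then a lamination. The duality between an annulus and its hole, which we use several times, is that of \cite{LS,CLS}.

Proposition~\ref{prop-none} extends to closed subsets of a hypersurface the nonexistence of Levi-flat hypersurfaces in $\cp^n$, $n\geq3$, which is due to Lins Neto \cite{LN}, Siu \cite{Siu}, and Cao and Shaw \cite{CaS} in the real-analytic, smooth and Lipschitz cases. As in \cite{Siu,CaS}, the contradiction comes from a normal bundle which is both positive and topologically trivial. The use of harmonic currents and their $\dbar$-primitives follows Forn\ae ss and Sibony \cite{FoS}.

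Two questions are not decided here. We do not determine whether the conditions of Corollary~\ref{cor-plane} always hold, and we do not treat closed range on $\Omega$ in higher degrees.

\section{Local theory near a Lipschitz boundary}

\subsection{Notation and preliminaries}
Throughout, $V$ has Lipschitz boundary. We denote by $\delta$ the distance to $bV$, and by $\delta_\Lambda$ the distance to a compact set $\Lambda$. For $t\geq0$ we put
\[ \norm{u}_t^2=\int_\Omega|u|^2\delta^t . \]
The letters $c,C$ denote positive constants which may change from line to line.

A real tangent vector $e$ at $a\in bV$ {\em points into $\Omega$} if, in local coordinates, $p+re'\in\Omega$ for all $p\in\ol\Omega$ near $a$, all $e'$ near $e$, and all small $r>0$. Such vectors form a non-empty convex cone, and the condition is open in $(a,e)$. By a partition of unity there is a smooth vector field which points into $\Omega$ at every point of $bV$.

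Holomorphic coordinates $(z,w)\in\cx^{n-1}\times\cx$, $w=x+iy$, centered at a point of $bV$, are called {\em adapted} if $\partial/\partial y$ points into $\Omega$. Near the origin we then have $V=\{y<g(z,x)\}$ with $g$ Lipschitz, and $\delta$ is comparable to $|y-g|$. We write $z=(z_1,z')$ with $z'\in\cx^{n-2}$.

We will use two standard facts about a compact set $\Lambda\neq\emptyset$ with pseudoconvex complement $G$ in a compact K\"ahler manifold $(X,\omega)$. First, $i\partial\dbar(-\log\delta_\Lambda)\geq-C\omega$ on $G$ (see \cite{El}). Second, if $X=\cp^n$ with the Fubini--Study metric, then by Takeuchi's theorem \cite{Ta}, $G$ is Stein and
\begin{equation}\label{eq-takeuchi}
i\partial\dbar(-\log\delta_\Lambda)\geq c\,\omega .
\end{equation}

\subsection{An estimate in $\cx^2$}
Fix $L,M>0$, and let
\[ Q_r=\{(z,w)\in\cx^2:\ |z|<r,\ |x|<r,\ |y|<Mr\}. \]
Let $g$ be an $L$-Lipschitz function on $\{|z|<4,\ |x|<4\}$ with $|g|<M/2$. Put $Q^-=Q_4\cap\{y<g\}$ and $Q^+=Q_4\cap\{y>g\}$.

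\begin{lem}\label{lem-local}
Suppose that $Q^-$ is pseudoconvex. There is a constant $C$, depending only on $L$ and $M$, such that for all $t\geq0$ and $u\in\mathcal C_0^\infty(Q_1)$,
\[ \int_{Q^+}|u|^2(y-g)^t\leq C\int_{Q^+}|\dbar u|^2(y-g)^t . \]
\end{lem}

\begin{proof}
We first claim that for each $\dbar$-closed $f\in W^1_{0,1}(Q^-)$ there is a function $\Phi$ on $Q^-\cap Q_2$ with $\dbar\Phi=f$ and $\norm{\Phi}_{W^1}\leq C\norm f_{W^1}$.

The form $\partial f/\partial y$ is $\dbar$-closed. By H\"ormander's theorem \cite{Ho1}, there is a function $b$ on $Q^-$ with $\dbar b=\partial f/\partial y$ and $\norm b_{L^2}\leq C\norm f_{W^1}$. Let $d$ be the distance to $bQ^-$. For a compactly supported function, the $L^2$ norm of the gradient is a constant multiple of that of $\dbar$. Applying this to $\max(d-\varepsilon,0)\,b$ and letting $\varepsilon\to0$, we get
\begin{equation}\label{eq-cacc}
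\norm{d\,\nabla b}_{L^2(Q^-)}\leq C\norm f_{W^1}.
\end{equation}
Let $\zeta(y)$ be a smooth function equal to $0$ for $y\leq-3M$ and to $1$ for $y\geq-2M$. On $Q^-\cap Q_3$ set
\[ \Phi_0(z,x+iy)=\int_{-\infty}^y(\zeta b)(z,x+is)\,ds . \]
On $Q^-\cap Q_3$ we have $g-y\leq Cd$. Hardy's inequality
\[ \int_{-\infty}^g\Big|\int_{-\infty}^yH(s)\,ds\Big|^2dy\leq4\int_{-\infty}^g|H(y)|^2(g-y)^2\,dy \]
and \eqref{eq-cacc} therefore give $\norm{\Phi_0}_{W^1}\leq C\norm f_{W^1}$. For $y>-2M$, integration by parts shows that
\[ \dbar\Phi_0=f+f_1,\qquad\text{where } f_1=\int_{-3M}^{-2M}\big(b\,\dbar\zeta-\zeta'f\big)(z,x+is)\,ds . \]
The form $f_1$ is $\dbar$-closed and its coefficients do not depend on $y$. Hence it is defined and $\dbar$-closed on the whole convex set $Q_3$, with $\norm{f_1}_{L^2}\leq C\norm f_{W^1}$. We solve $\dbar\Phi_1=f_1$ in $L^2(Q_3)$. By interior regularity, $\norm{\Phi_1}_{W^1(Q_2)}\leq C\norm f_{W^1}$. The function $\Phi=\Phi_0-\Phi_1$ proves the claim.

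Now let $u\in\mathcal C_0^\infty(Q_1)$. Let $\psi$ be equal to $\ol u\,d\ol z\wedge d\ol w$ on $Q^+$ and to $0$ elsewhere. Using the Newton potential of $\psi$, we find $f\in W^1_{0,1}(Q_4)$ with $\dbar f=\psi$ and $\norm f_{W^1}\leq C\norm u_{L^2(Q^+)}$. Apply the claim to $f|_{Q^-}$, and extend $\Phi$ to an element of $W^1(Q_1)$ by the reflection $y\mapsto2g-y$. The form $\gamma=f-\dbar\Phi$ vanishes on $Q^-\cap Q_1$, and satisfies $\dbar\gamma=\psi$ and $\norm\gamma_{L^2}\leq C\norm u_{L^2(Q^+)}$ on $Q_1$. Thus
\[ \norm u^2_{L^2(Q^+)}=c\,\Big|\int\dbar u\wedge\gamma\wedge dz\wedge dw\Big|\leq C\norm{\dbar u}_{L^2(Q^+)}\norm u_{L^2(Q^+)}, \]
which is the case $t=0$.

For $s>0$, apply this case to $u(z,w+is)$, cut off in the region $y<-M/2$. We obtain $\int_{y>g+s}|u|^2\leq C\int_{y>g+s}|\dbar u|^2$. Multiplying by $ts^{t-1}$ and integrating in $s$ gives the case $t>0$.
\end{proof}

\subsection{Closed subsets of the boundary}
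The next two lemmas do not require $V$ to be pseudoconvex.

\begin{lem}\label{lem-lam}
A non-empty compact set $\Lambda\subset bV$ is a lamination if and only if $X\setminus\Lambda$ is pseudoconvex. In that case, in adapted coordinates at a point of $\Lambda$, the set $\Lambda$ coincides near $0$ with a union of holomorphic graphs $w=f_t(z)$ over a ball $B$, where $t$ ranges over a compact set $\Sigma\subset\rl$. For $t>t'$, $z\in B$, and every multi-index $I$,
\begin{equation}\label{eq-lip}
\re(f_t-f_{t'})\geq c\,(t-t'),\qquad |\partial_z^I(f_t-f_{t'})|\leq C_I(t-t').
\end{equation}
\end{lem}

\begin{proof}
The complement of a lamination is locally the interior of an intersection of complements of hypersurfaces, so it is pseudoconvex.

For the converse we use the following theorem, due to Chirka \cite{Chi} and based on the two-dimensional theorem of Shcherbina \cite{Shc}. Let $\Gamma$ be the graph $y=g(z,x)$ of a continuous function on a convex domain $D\subset\cx^{n-1}\times\rl$, and let $a\in\Gamma$. Suppose that each of the two components of $(D\times\rl)\setminus\Gamma$ carries a holomorphic function which does not extend to a neighborhood of $a$. Then $\Gamma$ contains a germ of a holomorphic graph $w=f(z)$ through $a$.

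Suppose that $X\setminus\Lambda$ is pseudoconvex. We work near $0$ in adapted coordinates, with Euclidean distances, and let $L$ be the Lipschitz constant of $g$. Both sides of $bV$ lie in the complement of $\Lambda$, so the theorem provides a germ $f$ through each $a=(z_0,w_0)\in\Lambda$.

This germ lies in $\Lambda$. Indeed, on a small ball centered at $z_0$, the functions
\[ z\mapsto\log s-\log\delta_\Lambda(z,f(z)+is) \]
are plurisubharmonic, non-negative at $z_0$, and bounded above uniformly for small $s>0$. If the graph of $f$ left $\Lambda$, they would tend to $-\infty$ on an open set as $s\to0$. This contradicts the sub-mean value inequality.

Differentiating $\im f=g(z,\re f)$ in the directions on which $df$ is purely imaginary gives $|df|\leq L$. Also, the difference $h$ of two holomorphic functions whose graphs lie in $bV$ satisfies $|\im h|\leq L|\re h|$. By the open mapping theorem, on a connected set either $h\equiv0$, or one of $\pm h$ takes its values in a fixed sector $\{|\arg\zeta|<\kappa\pi/2\}$ with $\kappa<1$.

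It follows that $f$ continues, with graph in $\Lambda$, to a ball of fixed radius about $z_0$. To see this, suppose that $f$ is defined on a smaller ball. It extends continuously to each boundary point $z_*$, and there is a germ $f_*$ through $(z_*,f(z_*))\in\Lambda$. If $h=f-f_*$ were not identically zero, Harnack's inequality for $\re(\pm h)^{1/\kappa}$ would give $|h(z)|\geq c|z-z_*|^\kappa$ along the radius ending at $z_*$. This contradicts $|dh|\leq2L$. So $f$ extends past every $z_*$.

Thus near $0$ the set $\Lambda$ is a union of disjoint graphs over a fixed ball. We label them by $t=\re f(0)$. After shrinking the ball, \eqref{eq-lip} follows from Harnack's inequality for $\re(f_t-f_{t'})$ and the Cauchy estimates.
\end{proof}

\begin{lem}\label{lem-peak}
Let $\Lambda\subset bV$ be a non-empty compact set which is not a lamination. Then there are adapted coordinates centered at a point of $\Lambda$, and a function
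\[ h(z,w)=P(z,w)-A|z'|^2, \]
where $P$ is a holomorphic polynomial with $P(0)=0$ and $A>0$, such that
\begin{equation}\label{eq-peak}
\re h(p)\leq-c|p|^2\quad\text{for $p\in\Lambda$ near $0$.}
\end{equation}
If $X=\cp^n$, the coordinates can be taken to be affine.
\end{lem}

\begin{proof}
By Lemma~\ref{lem-lam}, there is a coordinate ball $D$ such that $D\setminus\Lambda$ is not pseudoconvex. By \cite[Theorem~4.1.25]{Ho2}, there are a boundary point $a$ of $D\setminus\Lambda$, a real quadratic polynomial $\varphi$, and a vector $v$ with the following properties: $\varphi(a)=0$, $d\varphi(a)\neq0$, $\partial\varphi(a)v=0$, the Levi form of $\varphi$ is positive on $v$, and $\{\varphi>0\}\subset D\setminus\Lambda$ near $a$. Since $D$ is convex, $a\notin bD$, so $a\in\Lambda$.

Choose a vector $e$ pointing into $\Omega$ at $a$ with $\partial\varphi(a)e\neq0$. After an affine change of coordinates, $a=0$, $e=\partial/\partial y$, and the complex span of $v$ and $e$ is $\{z'=0\}$. Replacing $\varphi$ by $\exp(N\varphi)-1$ with $N$ large makes it strictly plurisubharmonic on this plane at $0$. For large $A$, the function $\varphi+A|z'|^2$ is then strictly plurisubharmonic at $0$. If $P$ is its Levi polynomial, we have $\varphi+A|z'|^2\geq\re P+c|p|^2$ near $0$. Since $\varphi\leq0$ on $\Lambda$, we obtain \eqref{eq-peak}.
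\end{proof}

\section{General condition for closed range}

\subsection{Proof of Theorem~\ref{thm-general}}
Fix an open set $U$ with $V\Subset U\Subset\wt\Omega$. If $\wt\Omega=X$ is compact we take $U=X$.

\begin{prop}\label{prop-basic}
Suppose that $V$ is pseudoconvex and $bV$ contains no lamination. For each $t\geq0$ there are a compact set $K\subset\Omega$ and a constant $C$ such that
\begin{equation}\label{eq-basic}
\norm u_t\leq C\big(\norm{\dbar u}_t+\norm u_{L^2(K)}\big)\qquad\text{for all }u\in\mathcal C_0^\infty(U,E).
\end{equation}
\end{prop}

\begin{proof}
If not, there are $u_j\in\mathcal C_0^\infty(U,E)$ with $\norm{u_j}_t=1$, $\norm{\dbar u_j}_t\to0$, and $u_j\to0$ in $L^2_{\rm loc}(\Omega)$. After passing to a subsequence, the measures $|u_j|^2\delta^t\,d\mathrm{vol}|_\Omega$ converge weakly to a probability measure $\mu$ on $bV$. Its support $\Lambda$ is not a lamination. Take the coordinates and the function $h$ given by Lemma~\ref{lem-peak}.

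After a dilation, and for a suitable $M$, we may assume that $E$ is holomorphically trivial and \eqref{eq-peak} holds on $Q_4\times\{|z'|<1\}$, where $Q_4$ is taken in the variables $(z_1,w)$. We may also assume that Lemma~\ref{lem-local} applies, with a single constant, on all the slices $z'=\text{const}$. Let $\chi\in\mathcal C_0^\infty(Q_1\times\{|z'|<1\})$ be a real cutoff equal to $1$ near $0$, and let $\tau>0$.

The function $h$ is holomorphic on each slice. We apply Lemma~\ref{lem-local} to the components of $\chi e^{\tau h}u_j$, integrate in $z'$, and let $j\to\infty$. This gives
\[ \int\chi^2e^{2\tau\re h}\,d\mu\leq C\int|\dbar\chi|^2e^{2\tau\re h}\,d\mu , \]
with $C$ independent of $\tau$. By \eqref{eq-peak}, the right side is at most $Ce^{-2c_1\tau}$ for some $c_1>0$. On a small neighborhood of $0$ we have $\chi=1$ and $\re h\geq-c_1/2$. This neighborhood has positive measure, because $0\in\Lambda$. So the left side is at least $ce^{-c_1\tau}$, which is impossible for large $\tau$.
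\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-general}]
Let $\chi\in\mathcal C_0^\infty(U)$ be equal to $1$ near $\ol V$, and let $u\in\operatorname{Dom}\dbar$ on $\Omega$. Since $bV$ is Lipschitz, $\chi u$ is a limit in the graph norm of restrictions of sections in $\mathcal C_0^\infty(U,E)$. Hence \eqref{eq-basic} with $t=0$ applies to $\chi u$.

The extension of $(1-\chi)u$ by zero lies in $\operatorname{Dom}\dbar$ on $\wt\Omega$. By hypothesis, its distance from $\bs(\wt\Omega,E)$ is at most $C\norm{\dbar((1-\chi)u)}_0$. Let $\mathcal H$ be the closure of $\bs(\wt\Omega,E)|_\Omega$ in $L^2(\Omega,E)$, and enlarge $K$ so that it contains the support of $d\chi$. Adding the two estimates, we find that
\[ \norm u_0=\dist(u,\mathcal H)\leq C\big(\norm{\dbar u}_0+\norm u_{L^2(K)}\big)\qquad\text{for }u\in\operatorname{Dom}\dbar\cap\mathcal H^\perp . \]
By interior regularity and Rellich's theorem, restriction from $\operatorname{Dom}\dbar$ to $L^2(K)$ is compact. Therefore $\dbar$ has closed range and finite dimensional kernel on $\operatorname{Dom}\dbar\cap\mathcal H^\perp$. Since $\dbar$ vanishes on $\mathcal H$, the theorem follows.
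\end{proof}

\subsection{Proof of Theorem~\ref{thm-converse}}
We first show that holomorphic sections of slow growth are square integrable when condition (2) holds.

\begin{lem}\label{lem-improve}
Let $X$ be compact and $\Omega=X\setminus\ol V$. Suppose that $H^{0,1}_{L^2}(\Omega,E)$ is Hausdorff and $\bs(\Omega,E)$ is finite dimensional. Then there are $t\in(0,1)$ and $C$ such that $\norm s_0\leq C\norm s_t$ for every holomorphic section $s$ of $E$ on $\Omega$.
\end{lem}

\begin{proof}
The hypotheses imply that \eqref{eq-basic} holds with $t=0$ on $\operatorname{Dom}\dbar$, for some compact $K\subset\Omega$. Let $s$ be holomorphic with $\norm s_t<\infty$, where $t\in(0,1)$ will be chosen below. For small $r>0$ put
\[ N(r)=\int_\Omega\frac{\delta^2|s|^2}{\delta^2+r^2},\qquad D(r)=-rN'(r)=2\int_\Omega\frac{r^2\delta^2|s|^2}{(\delta^2+r^2)^2}. \]
Choose a partition of unity $\chi_0,\dots,\chi_m$ near $\ol\Omega$, with $\chi_0$ supported in $\Omega$ and each other $\chi_i$ supported in an adapted chart on which $E$ is holomorphically trivial. Let $s_0=s$, and for $i\geq1$ let $s_i(z,w)=s(z,w+\sqrt{-1}\,r)$ in the $i$-th chart. Put $u=\sum\chi_is_i$.

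The translations take $\{\delta\leq r\}$ into $\{cr\leq\delta\leq Cr\}$, so on the support of $\chi_i$ we have $\int_{\delta\leq r}|s_i|^2\leq CD(r)$. By the Cauchy estimates, we also have there
\[ \int_{\delta>r}|s_i-s|^2\leq Cr^2\int_{\delta>cr}|s|^2\delta^{-2}\leq CD(r). \]
Since $\dbar u=\sum s_i\,\dbar\chi_i=\sum(s_i-s)\,\dbar\chi_i$, it follows that
\[ \norm{\dbar u}_0^2+\int_{\delta>r}|u-s|^2\leq CD(r). \]
Moreover $N(r)\leq\int_{\delta>r}|s|^2+D(r)$. Applying \eqref{eq-basic} to $u$, we obtain
\[ N(r)\leq-C_1rN'(r)+N_0,\qquad N_0=C\norm s^2_{L^2(K)}, \]
with constants independent of $s$, $r$ and $t$. This says that $r^{1/C_1}(N(r)-N_0)$ is non-increasing. Choose $t<1/C_1$. Since $N(r)\leq r^{-t}\norm s_t^2$, that function tends to $0$ as $r\to0$. Hence $N(r)\leq N_0$ for all small $r$, and so $\norm s_0^2\leq N_0\leq C\norm s_t^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-converse}]
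Theorem~\ref{thm-general} with $\wt\Omega=X$ shows that (1) implies (2).

Suppose that (2) holds and that $\Lambda\subset bV$ is a lamination. The set $G=X\setminus\Lambda$ is pseudoconvex and contains $\Omega$. In adapted coordinates at a point of $\Lambda$, let $w=f(z)$ be the plaque through $0$. Let $\chi$ be a cutoff with small support which equals $1$ near $0$, and let $p_r=(0,ir)\in\Omega$ for small $r>0$.

Fix a K\"ahler form $\omega$. Choose functions $\psi_r$ with $\psi_r=2n\log\dist(\cdot,p_r)+O(1)$ and $i\partial\dbar\psi_r\geq-C\omega$, uniformly in $r$. If $E$ is a sufficiently high power of an ample line bundle, then for all $t\in(0,1)$ and all small $r$,
\begin{equation}\label{eq-curv}
i\Theta(E)+\operatorname{Ric}(\omega)+i\partial\dbar(\psi_r-t\log\delta_\Lambda)\geq\omega\quad\text{on }G.
\end{equation}
On $\cp^n$ with $\omega=i\partial\dbar\log|Z|^2$, the trivial bundle satisfies \eqref{eq-curv}. Indeed, $\operatorname{Ric}(\omega)=(n+1)\omega$, and we can use \eqref{eq-takeuchi} and $\psi_r=n\log(|Z\wedge Z_r|^2/|Z|^2)$, where $Z_r$ is a unit vector representing $p_r$.

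Take $t$ as in Lemma~\ref{lem-improve} for this $E$, and let $e$ be a local holomorphic frame of $E$. Since $\delta_\Lambda\leq C|w-f(z)|$, the form $e\,\dbar\chi/(w-f)$ has bounded norm in $L^2(G,\delta_\Lambda^te^{-\psi_r})$ as $r\to0$. By \eqref{eq-curv} and the $L^2$ existence theorem \cite{De}, it is equal to $\dbar v_r$, with $v_r$ bounded in the same weighted norm. (One solves on the Stein manifold obtained by removing an ample divisor from $G$; the equation extends across the divisor.) The section $v_r$ is holomorphic near $p_r$, and the singular weight forces $v_r(p_r)=0$. Hence
\[ s_r=\frac{\chi e}{w-f}-v_r \]
is holomorphic on $G$, with $\norm{s_r}_t\leq C$ and $|s_r(p_r)|\geq c/r$.

By Lemma~\ref{lem-improve}, the $s_r$ form a bounded subset of $\bs(\Omega,E)$. For $s\in\bs(\Omega,E)$, the mean value inequality on a polydisc about $p_r$ contained in $\Omega$ is too weak for our purpose, so we use the plaque instead. The set
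\[ T_r=\{(z,w):\ |z|<\rho,\ |w-f(z)-ir|<c_2r\} \]
lies in $\Omega$ for fixed small $\rho,c_2>0$, because the graph of $f$ lies in $bV$. In the holomorphic coordinates $(z,w-f(z))$ it is the product of a ball and a disc, centered at $p_r$. Therefore $r|s(p_r)|\leq C\norm s_{L^2(T_r)}$. The right side tends to $0$ as $r\to0$, uniformly on bounded subsets of the finite dimensional space $\bs(\Omega,E)$. This contradicts $|s_r(p_r)|\geq c/r$.
\end{proof}

\section{Laminations in projective space}

\begin{prop}\label{prop-none}
Let $V\subset\cp^n$, $n\geq3$, be an open set with Lipschitz boundary. Then $bV$ contains no lamination.
\end{prop}

Suppose that $\Lambda\subset bV$ is a lamination. Let $G=\cp^n\setminus\Lambda$, and let $\omega$ be the Fubini--Study form. We use the charts of Lemma~\ref{lem-lam}, and denote by $P_t$ the graph of $f_t$. The operators $d,\partial,\dbar$ along the plaques are written $d_b,\partial_b,\dbar_b$. We will construct a current $S$ and a form $\alpha$, and compute $\langle S,\alpha\rangle$ in two ways.

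\subsection{A non-zero pairing}
By Garnett's theorem (\cite{Ga}; see \cite{Ca} for laminations), there is a probability measure on $\Lambda$ which annihilates the Laplacian along the plaques of every function that is continuous together with its first two derivatives along the plaques. In a chart, this measure has the form $h_t\,\omega^{n-1}|_{P_t}\,d\mu(t)$, where $\mu$ is a finite measure on $\Sigma$ and each $h_t$ is a positive harmonic function on $P_t$. We normalize $h_t$ to be $1$ at $z=0$. Then all derivatives of the $h_t$ are locally bounded, uniformly in $t$.

For a continuous $(1,1)$-form $\eta$ along the plaques, we define $\langle T,\eta\rangle$ by the local formula
\[ \langle T,\eta\rangle=\int_\Sigma\int_{P_t}h_t\,\eta\wedge\omega^{n-2}\,d\mu(t). \]
Thus $\langle T,\partial_b\dbar_b\varphi\rangle=0$ for all functions $\varphi$ as above. For a $(0,1)$-form $a$ along the plaques, put $\langle S,a\rangle=\langle T,\partial_ba\rangle$. Integration by parts gives locally
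\begin{equation}\label{eq-S}
\langle S,a\rangle=-\int_\Sigma\int_{P_t}\partial h_t\wedge a\wedge\omega^{n-2}\,d\mu(t).
\end{equation}
So $S$ is continuous for uniform convergence of forms along the plaques. It defines a $\dbar$-closed current of bidegree $(n,n-1)$ on $\cp^n$.

Let $\nu$ be a smooth vector field pointing into $\Omega$ along $bV$. It is nowhere tangent to a plaque. In each chart, the conormal form $\xi=dw-df_t$ therefore satisfies $\xi(\nu)\neq0$. Cover $\Lambda$ by finitely many charts $U_j$, so small that $\theta_j=\log\xi_j(\nu)$ has a continuous branch. The ratios $\xi_j/\xi_k$ are holomorphic along the plaques, so
\[ \alpha=\dbar_b\theta_j \]
is a globally defined $(0,1)$-form along the plaques. The function $\log|\xi_j|^2-2\re\theta_j$ is also globally defined. The cotangent bundle of $\cp^n$ is negative in the sense of Griffiths, so $\log|\xi_j|^2$ is strictly plurisubharmonic on each plaque. Hence
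\begin{equation}\label{eq-nonzero}
2\re\big(i\langle S,\alpha\rangle\big)=\big\langle T,\,i\partial_b\dbar_b\log|\xi_j|^2\big\rangle>0 .
\end{equation}

\subsection{Primitives of $S$}
\begin{lem}\label{lem-prim}
There is an integrable $(n,n-2)$-form $\sigma$ on $\cp^n$ such that $\dbar\sigma=S$. It can be chosen so that $\sigma=\dbar v$ on $G$, where $\sigma$ and $v$ both belong to $L^2(G,\delta_\Lambda^{1/2})$.
\end{lem}

\begin{proof}
By \eqref{eq-S} and a partition of unity, $S$ is a finite sum of currents
\[ S_j=\int_\Sigma[P_t]\wedge s_t\,d\mu(t), \]
each compactly supported in a chart. Here the $s_t$ are compactly supported $(n-1,n-2)$-forms in the variable $z$, with uniformly bounded derivatives. Let $\wt\chi$ be a cutoff in the chart which equals $1$ near the support of $S_j$, and put
\[ \sigma_j=\frac{\wt\chi}{2\pi i}\int_\Sigma\frac{dw\wedge s_t}{w-f_t(z)}\,d\mu(t). \]
By the Poincar\'e--Lelong formula, both $\sigma_j$ and $S_j-\dbar\sigma_j$ are forms bounded by $C\int_\Sigma|w-f_t(z)|^{-1}d\mu(t)$. By Minkowski's inequality, this function is in $L^q$ for all $q<2$. It is also in $L^2(\delta_\Lambda^{1/2})$, because $\delta_\Lambda\leq C|w-f_t(z)|$.

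The remainder $S-\dbar\sum\sigma_j$ is a $\dbar$-closed form in $L^q$. Since $H^{n,n-1}(\cp^n)=0$, it is equal to $\dbar\sigma'$ with $\sigma'\in W^{1,q}$. For $q$ close to $2$ we have $W^{1,q}\subset L^2$. We take $\sigma=\sigma'+\sum\sigma_j$.

On the Stein manifold $G$, the form $\sigma$ is $\dbar$-closed of bidegree $(n,n-2)$, and $n-2\geq1$. By \eqref{eq-takeuchi}, the $L^2$ existence theorem \cite{De} with the weight $-\frac12\log\delta_\Lambda$ provides $v$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-none}}
We first extend $\theta_j$ off $\Lambda$. By \eqref{eq-lip}, the functions $f_t$, $d_zf_t$, $\theta_j$ and $d_z\theta_j$ are Lipschitz in $(z,t)\in B\times\Sigma$. Extend $f_t$ and $\theta_j$ across the gaps of $\Sigma$ by linear interpolation in $t$. Beyond an endpoint $t_0$ of $\Sigma$, put $f_t=f_{t_0}+t-t_0$ and keep $\theta_j$ constant in $t$. By \eqref{eq-lip}, the map $(z,t,s)\mapsto(z,f_t(z)+is)$ is bi-Lipschitz from $B\times\rl^2$ onto $B\times\cx$. Define a Lipschitz function $\wt\theta_j$ by
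\[ \wt\theta_j(z,f_t(z)+is)=\theta_j(z,t). \]
The tangent planes of the graphs $w=f_t(z)+is$, and the derivatives of $\wt\theta_j$ along them, are Lipschitz functions of the point. Consequently, for almost every $p$, every nearby $p'\in\Lambda$, and every unit vector $e$ tangent to the plaque at $p'$,
\begin{equation}\label{eq-tang}
|d\wt\theta_j(p)e-d_b\theta_j(p')e|\leq C|p-p'| .
\end{equation}
Since $d\wt\theta_j$ is bounded, this remains true in any smooth coordinates.

Choose $\chi_j\in\mathcal C_0^\infty(U_j)$ with $\sum\chi_j=1$ near $\Lambda$, and put
\[ \beta=\sum_j\dbar\chi_j\wedge\dbar\wt\theta_j . \]
This is a bounded $\dbar$-closed $(0,2)$-form on $\cp^n$. Let $\theta_j^\varepsilon$ be the mollifications of $\wt\theta_j$ in the charts, and let $\alpha^\varepsilon=\sum\chi_j\dbar\theta_j^\varepsilon$. By \eqref{eq-tang}, the restrictions of $\alpha^\varepsilon$ to the plaques converge uniformly to $\alpha$. Also $\dbar\alpha^\varepsilon\to\beta$ boundedly and almost everywhere. Since $S=\dbar\sigma$, we obtain
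\begin{equation}\label{eq-pair}
\langle S,\alpha\rangle=\pm\int_{\cp^n}\sigma\wedge\beta .
\end{equation}

We claim that almost everywhere near $\Lambda$,
\begin{equation}\label{eq-small}
|\dbar\delta_\Lambda\wedge\beta|\leq C\delta_\Lambda .
\end{equation}
Let $p'\in\Lambda$ be a point nearest to $p$, and let $H$ be the tangent space of the plaque at $p'$, regarded as a constant hyperplane in a chart. A shortest geodesic from $p'$ to $p$ is orthogonal to $H$ at $p'$, so $d\delta_\Lambda(p)|_H=O(\delta_\Lambda)$. By \eqref{eq-tang}, we have $\dbar\wt\theta_j(p)|_H=\alpha(p')+O(\delta_\Lambda)$ for each relevant $j$. Since $\sum\dbar\chi_j=0$, this gives $\beta(p)|_H=O(\delta_\Lambda)$. As $H$ has complex codimension one, a $(0,3)$-form is determined by its values on triples of vectors of which two belong to $\ol H$. This proves \eqref{eq-small}.

Let $\kappa$ be a smooth function on $\rl$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and put $\kappa_\varepsilon=\kappa(\delta_\Lambda/\varepsilon)$. By \eqref{eq-small}, the forms $\dbar\kappa_\varepsilon\wedge\beta$ are uniformly bounded. They are supported in $A_\varepsilon=\{\varepsilon\leq\delta_\Lambda\leq2\varepsilon\}$, which has volume $O(\varepsilon)$ because $\Lambda\subset bV$. By Lemma~\ref{lem-prim} and the Cauchy--Schwarz inequality,
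\[ \Big|\int\kappa_\varepsilon\,\sigma\wedge\beta\Big|=\Big|\int v\wedge\dbar\kappa_\varepsilon\wedge\beta\Big|\leq C\Big(\int_{A_\varepsilon}\delta_\Lambda^{-1/2}\Big)^{1/2}\leq C\varepsilon^{1/4}. \]
Since $\Lambda$ has measure zero, it follows that $\int\sigma\wedge\beta=0$. Then \eqref{eq-pair} contradicts \eqref{eq-nonzero}. \qed

\section{Proof of Theorem~\ref{thm-proj}}

In the first two subsections we assume that $n\geq2$, that $V\subsetneq\cp^n$ is pseudoconvex, and that $bV$ contains no lamination. By Proposition~\ref{prop-none}, the last assumption is automatic for $n\geq3$. Part (1) of Theorem~\ref{thm-proj} is then a special case of Theorem~\ref{thm-general}.

\subsection{Extension of holomorphic sections}
Since $V$ is Stein and $n\geq2$, we have $H^1_c(V,\rl)=0$. So $\cp^n\setminus V$ is connected, and hence so is $\Omega$. Every holomorphic vector bundle on $\cp^n$ is a subbundle of a sum of line bundles. It therefore suffices to prove part (2) for $E=\mathcal O(l)$.

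Suppose that a holomorphic section of $\mathcal O(l)$ on $\Omega$ does not extend. Regard it as a homogeneous function on the cone over $\Omega$ in $\cx^{n+1}\setminus\{0\}$. Let $R(Z)$ be the radius of the largest ball about $Z$ to which its germ at $Z$ extends holomorphically. If $R(Z)>|Z|$ at some point, Euler's equation at the origin shows that the function is a homogeneous polynomial. So $R(Z)\leq|Z|$ everywhere.

The function $R$ is locally $1$-Lipschitz, and $-\log R$ is plurisubharmonic. Hence $d=R(Z)/|Z|$ defines a function on $\Omega$ which extends to a Lipschitz function on $\ol\Omega$, with
\[ d\geq c\,\delta,\qquad i\partial\dbar(-\log d)\geq c\,\omega\quad\text{on }\Omega . \]
We use the local maximum principle of \cite{Sl}: on a relatively closed subset of an open set in $\cx^2$ with pseudoconvex complement, a function which is plurisubharmonic near a compact piece attains its maximum over that piece on the relative boundary. In adapted affine coordinates, we apply it on
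\[ F=\ol\Omega\cap\{z'=0\}\cap\{|p|\leq\rho\}, \]
with $\rho$ small. Let $e=\partial/\partial y$. For small $r>0$ we have $F+re\subset\Omega$, and $d\geq cr$ on this set.

Suppose first that $d$ has a positive minimum on $\ol\Omega$. The minimum is attained at a point of $bV$, which we take as origin. For small $\varepsilon>0$, apply the maximum principle to $-\log d(p+re)-\varepsilon|p|^2$ and let $r\to0$. We get $-\log d(0)\leq-\log d(0)-\varepsilon\rho^2$, which is absurd.

So $\Lambda=\{d=0\}$ is a non-empty compact subset of $bV$. It is not a lamination. Take the coordinates and the function $h$ of Lemma~\ref{lem-peak}, and consider on $F$ the function
\[ \varphi(p)=\tau\re h(p)-\log d(p+re),\qquad\tau>0 . \]
Since $d(0)=0$, we have $\varphi(0)\geq-\log r-C$. By \eqref{eq-peak}, there is $c_1>0$ such that the compact set $F\cap\{|p|=\rho,\ \re h\geq-c_1\}$ does not meet $\Lambda$. On this set $\varphi\leq C\tau+C$ for small $r$. On the rest of $F\cap\{|p|=\rho\}$ we have $\varphi\leq-c_1\tau-\log r+C$. If we first take $\tau$ large and then $r$ small, the maximum principle is violated. This proves part (2).

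\subsection{Sobolev estimates on the hole}
Let $k\geq1$ and $m=k-1$. Let $E^\vee$ be the bundle of $(n,0)$-forms with values in $E^*$, and let $\mathcal H=H^0(\cp^n,E^\vee)$. We claim that
\begin{equation}\label{eq-weighted}
\inf_{s\in\mathcal H}\norm{u-s}_{2m}\leq C\norm{\dbar u}_{2m}\qquad\text{for }u\in\mathcal C^\infty(\cp^n,E^\vee).
\end{equation}
Otherwise there are sections $u_j$ of norm one, orthogonal to $\mathcal H$ in the weighted space, with $\dbar u_j\to0$. By Proposition~\ref{prop-basic} and Rellich's theorem, a subsequence converges in norm. The limit is holomorphic on $\Omega$, so it lies in $\mathcal H$ by part (2). This is a contradiction.

Assume first that $E$ is a sum of line bundles, so that $H^{0,n-1}(\cp^n,E)=0$. Let $f\in W^k_{0,n-1}(V,E)$ be $\dbar$-closed, and extend it to a form $\wt f$ of class $W^k$ on $\cp^n$. The form $\psi=\dbar\wt f$ is of class $W^m$ and vanishes on $V$. By Hardy's inequality, $\delta^{-m}\psi\in L^2(\Omega)$. By Stokes' theorem, $\psi$ annihilates $\mathcal H$. Hence \eqref{eq-weighted} and the Hahn--Banach theorem give a $(0,n-1)$-form $\gamma$ such that
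\[ \gamma=0\text{ on }V,\qquad\delta^{-m}\gamma\in L^2(\Omega),\qquad\dbar\gamma=\psi\text{ on }\cp^n . \]
Let $\mathcal A$ be the canonical solution operator for $\dbar$ on $\cp^n$, which is a pseudodifferential operator of order $-1$. Then $v=\mathcal A(\wt f-\gamma)$ satisfies $\dbar v=f$ on $V$.

It remains to check that $\mathcal A\gamma\in W^k(V)$. Off the diagonal, the derivatives of order at most $k$ of the kernel of $\mathcal A$ are bounded by $C\dist(p,p')^{-2n-m}$. For $p\in V$ and $p'\in\Omega$ we have $\dist(p,p')\geq\max(\delta(p),\delta(p'))$. So the derivatives of order at most $k$ of $\mathcal A\gamma$ at $p\in V$ are bounded by
\[ C\int_\Omega\dist(p,p')^{-2n}\,|\delta^{-m}\gamma|(p')\,dp' . \]
The integral of $\delta^{-1/2}$ over any ball of radius $R$ is at most $CR^{2n-1/2}$. Summing over dyadic shells gives
\[ \int_\Omega\dist(p,p')^{-2n}\delta(p')^{-1/2}\,dp'\leq C\delta(p)^{-1/2},\qquad p\in V, \]
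and the same holds with $V$ and $\Omega$ exchanged. By Schur's test, the kernel $\dist(p,p')^{-2n}$ maps $L^2(\Omega)$ boundedly to $L^2(V)$. Thus $v\in W^k(V)$.

For a general bundle $E$, choose an exact sequence $0\to E_1\to E_0\to E\to0$ of holomorphic vector bundles, where $E_0$ is a sum of line bundles. Using a smooth splitting, lift $f$ to a form $f_0\in W^k_{0,n-1}(V,E_0)$. Then $\dbar f_0\in W^k_{0,n}(V,E_1)$. Extend this form to $\cp^n$, and add a smooth form supported in $\Omega$ so that the result annihilates the finite dimensional space $H^0(\cp^n,E_1^\vee)$. By Serre duality and elliptic regularity, the result is $\dbar f_1$ for an $E_1$-valued form $f_1$ of class $W^k$. The form $f_0-f_1$ is a $\dbar$-closed lift of $f$ on $V$. We solve the equation for it and project the solution to $E$. This proves part (3). \qed

\subsection{The two-dimensional case}
\begin{proof}[Proof of Corollary~\ref{cor-plane}]
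The arguments of this section show that (1) implies (2), (3) and (5). It is clear that (5) implies (4). By Theorem~\ref{thm-converse}, (3) implies (1). If $bV$ contains a lamination $\Lambda$, then $\Omega$ lies in the Stein manifold $\cp^2\setminus\Lambda$; so (2) implies (1).

Finally, assume (4). Let $\psi$ be an $L^2$ form of bidegree $(2,2)$ which vanishes on $V$ and has integral zero. Write $\psi=\dbar f$ with $f\in W^1_{2,1}(\cp^2)$. Solve $\dbar\Phi=f$ in $W^1(V)$, and extend $\Phi$ to a form of class $W^1$ on $\cp^2$. Then $\gamma=f-\dbar\Phi$ is an $L^2$ form which vanishes on $V$, and $\dbar\gamma=\psi$. Since smooth functions are dense in $\operatorname{Dom}\dbar$, we get
\[ \Big|\int_\Omega u\,\psi\Big|\leq C\norm\gamma_{L^2}\norm{\dbar u}_{L^2(\Omega)}\qquad\text{for all }u\in\operatorname{Dom}\dbar . \]
The uniform boundedness principle now gives \eqref{eq-poincare}, which is (3).
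\end{proof}

\end{document}
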